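\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\varepsilon}

\title{Optimal Binary Search Trees in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
An optimal binary search tree minimizes the total search cost, given the access frequencies of $n$ ordered keys and of the gaps between them. Knuth showed in 1971 how to construct one in $O(n^2)$ time. Faster algorithms are known for approximate solutions and for restricted frequencies, but no $o(n^2)$ worst-case bound has been known, even when the frequencies are integers of $O(\log n)$ bits.

We give a Monte Carlo algorithm that constructs an exactly optimal tree for arbitrary $O(\log n)$-bit frequencies in $O(n^2/\log^{\delta}n)$ time on the word RAM, where $\delta>0$ is an absolute constant. The algorithm finds optimal choices throughout the dynamic programming table while evaluating only a vanishing fraction of its entries.
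\end{abstract}

\section{Introduction}

Constructing an optimal binary search tree is one of the standard examples of dynamic programming. The direct solution takes cubic time, and Knuth~\cite{Knuth71} reduced this to $O(n^2)$ by proving that optimal roots move monotonically. His algorithm spends constant amortized time on each of $\Theta(n^2)$ subproblems. Whether the problem can be solved in $o(n^2)$ time has been open since then.

We show that it can, with randomization, whenever the frequencies are polynomially bounded integers. We make no assumption on how the frequencies are arranged, and we allow both successful and unsuccessful searches.

\subsection{Problem Statement}

The input consists of weights $p_1,\dots,p_n$ for the \emph{keys} $1,\dots,n$, and weights $q_0,\dots,q_n$ for the \emph{gaps}. Gap $k$ lies between keys $k$ and $k+1$, where $0$ and $n+1$ are dummy keys of weight zero. A \emph{binary search tree} has the keys as its internal nodes and the gaps as its leaves, in symmetric order. With the root at depth $0$, its cost is
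\[
\sum_{k=1}^n p_k\bigl(1+\operatorname{depth}(\text{key }k)\bigr)+\sum_{k=0}^n q_k\operatorname{depth}(\text{gap }k).
\]
The task is to find a tree of minimum cost.

\section{Summary of Results and Related Work}

\paragraph*{Prior Results.}
The cubic dynamic program goes back to Gilbert and Moore~\cite{GM59}. Yao~\cite{Yao80} derived Knuth's speedup from a quadrangle inequality, and Bein \emph{et al.}~\cite{BGLZ09} derived it from total monotonicity. When all $p_k$ are zero, $O(n\log n)$ time suffices, by the method of Hu and Tucker~\cite{HT71}. Nearly optimal trees can also be found quickly~\cite{Meh75}. See Nagaraj~\cite{Nag97} for a survey.

The closest results to ours are exact subquadratic algorithms for special inputs. Larmore~\cite{Lar87} gave one for inputs with no long run of very light items. It takes $O(n^{1.6})$ time if every item has an $\Omega(1/n)$ fraction of the total weight. Karpinski, Larmore and Rytter~\cite{KLR96} obtained subquadratic average time for randomly permuted weights. These algorithms rely on deep subtrees of an optimal tree having few keys, which can fail for polynomially bounded weights.

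\paragraph*{New Results and Related Work.}
We prove the following two theorems. In both, $C$ is an arbitrary constant and $n$ is sufficiently large.

\begin{theorem}\label{thm:main}
Given integer weights $p_k,q_k\in[0,n^C]$, a randomized word-RAM algorithm computes a binary search tree in $O(n^2/\log^{\delta}n)$ worst-case time, where $\delta=1/1500$. The tree is optimal with probability at least $1-2^{-\frac12\sqrt{\log n}}$.
\end{theorem}

\begin{theorem}\label{thm:oracle}
Within the same time one can build a data structure that, given any interval of keys, reports the cost of an optimal tree for that interval in $O(\log n)$ time. For each interval, the answer is correct with probability at least $1-2^{-\frac12\sqrt{\log n}}$.
\end{theorem}

To our knowledge, Theorem~\ref{thm:main} is the first $o(n^2)$ bound that holds for all polynomially bounded weights. We have not optimized $\delta$. The proof uses both randomization and the bit representation of the weights. Deterministic algorithms and arbitrary real weights remain open.

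Our starting point is the algorithm of Gold and Sharir~\cite{GS18} for dynamic time warping. They cut the table into small boxes and determine, in bulk, the \emph{positions} of the optimal paths inside all boxes, without computing their costs. The positions for one box fit in a word, costs are evaluated on demand, and a Monge property keeps the number of evaluations small. We follow this plan. For recent results of a similar kind on the Fr\'echet distance, see Chan and Hair~\cite{CH26}.

Two obstacles arise. First, a comparison inside a box of the warping table splits into two parts, one for each input sequence. This allows Gold and Sharir to use Fredman's trick~\cite{Fre76} and dominance reporting~\cite{Chan08}. Our comparisons involve previously computed numbers from many boxes. We resolve them by simulating, on packed words, a randomized protocol for the sign of a sum. The idea of that protocol, locating the first significant digit by hashing, is from communication complexity~\cite{Nis93,Vio15}. Packed hash values were used for 3SUM by Baran, Demaine and P\u{a}tra\c{s}cu~\cite{BDP08}.

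Second, each batch of comparisons reads all explicitly stored numbers, so we need few batches and few stored numbers. We show that, outside a small part of the table, the recurrence can be replaced by one of very small depth. For this we shortcut spines of the tree, an idea familiar from parallel tree construction~\cite{AKLMT89}.

\section{Preliminaries, Tools, and the Quadratic Time Algorithm}

We use a word RAM with $\Theta(\log n)$-bit words and access to random bits. Logarithms are binary unless indicated, and $\lambda=\log\log n$. Hidden constants may depend on $C$.

We may assume that all input weights are positive. Indeed, replace each weight $x$ by $(2n+1)^2x+1$. The added ones contribute less than $(2n+1)^2$ to the cost of any tree. Hence a tree that is optimal for the new weights is optimal for the old ones, and its old cost is recovered by integer division.

\subsubsection*{The Quadratic Time Algorithm}

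Place segments of lengths $q_0,p_1,q_1,\dots,p_n,q_n$ consecutively on a line, starting at $0$. Let $[\ell_k,r_k]$ be the segment of key $k$, with the dummy keys at the two ends. An \emph{entry} is a pair $(i,j)$ with $0\le i<j\le n+1$. It stands for the keys and gaps strictly between keys $i$ and $j$, which have total weight $w(i,j)=\ell_j-r_i$. We say that the entry \emph{spans} these gaps. Its optimal cost satisfies $c(i,i+1)=0$ and, for $j>i+1$,
\begin{equation}\label{eq:rec}
c(i,j)=\min_{i<k<j}\bigl\{c(i,k)+c(k,j)+\ell_j-r_i\bigr\}.
\end{equation}
Let $\rho(i,j)$ be the smallest minimizer, that is, the smallest optimal root. Fix an integer $U=n^{O(1)}$ larger than the cost of every tree.

\begin{lemma}[Knuth~\cite{Knuth71}, Yao~\cite{Yao80}]\label{lem:ky}
For $i\le i'<j\le j'$ we have
\begin{equation}\label{eq:qi}
c(i,j)+c(i',j')\le c(i,j')+c(i',j).
\end{equation}
The root $\rho(i,j)$ is nondecreasing in $i$ and in $j$. All values $c(i,j)$ and $\rho(i,j)$ within an interval of $b$ indices can be computed in $O(b^2)$ time.
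\end{lemma}

\begin{lemma}[Galil and Park~\cite{GP90}, Larmore and Schieber~\cite{LS91}]\label{lem:online}
Let $a(k,j)$, for $0\le k<j\le b$, satisfy the quadrangle inequality~\eqref{eq:qi} and be accessible in constant time. The minima $\min_{k<j}\{y_k+a(k,j)\}$, for $j=1,\dots,b$, can be computed in $O(b)$ total time, even if each number $y_j$ with $j\ge1$ is supplied only after the $j$th minimum has been reported.
\end{lemma}

Weight ratios in optimal trees are bounded by a standard rotation argument; see~\cite{HLM86}. We need a version that allows heavy gaps.

\begin{lemma}\label{lem:balance}
If $k$ is an optimal root for $(i,j)$ and $w=w(i,j)$, then
\[
r_{k-1}-r_i\le \tfrac23 w\qquad\text{and}\qquad \ell_j-\ell_{k+1}\le\tfrac23 w .
\]
Every optimal tree has height $O(\log n)$.
\end{lemma}

\begin{proof}
By symmetry we consider only the first inequality, which is trivial for $k=i+1$. Otherwise, let the key $y$ be the left child of $k$ in an optimal tree, and put $R=p_k+w(k,j)$, so that $w=w(i,k)+R$. Rotating $y$ to the root cannot decrease the cost, so $w(i,y)+p_y\le R$. If $y=k-1$, this gives $r_{k-1}-r_i\le w/2$. If $y<k-1$, the right child of $y$ is a key. A double rotation that brings it to the root shows that $w(y,k)\le R$. Then $w(i,k)\le2R$, and $r_{k-1}-r_i\le w(i,k)\le 2w/3$.

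The same inequalities show that a subtree rooted at a key of depth two has weight at most $w/2$. The height bound follows.
\end{proof}

\subsubsection*{Boxes and Jobs}

Put $g=\lfloor\log^{1/25}n\rfloor$. A bit string is \emph{short} if it has $O(\log^{0.98}n)$ bits. Consider a function with short output, computable in $\polylog n$ time, whose arguments are $O(1)$ short strings and possibly one string of at most $\frac12\log n$ bits. It can be tabulated in $O(n)$ time, and then applied in constant time. We use a constant number of such tables.

A \emph{box} is a $g\times g$ array of \emph{cells}, and is of one of two kinds.
\begin{itemize}
\item A \emph{stored} box holds an explicit $O(\log n)$-bit integer in each cell.
\item A \emph{linked} box holds a list of $O(g)$ other boxes, and a short code that defines each of its cells as a sum of at most four cells of those boxes.
\end{itemize}
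The links must be acyclic. Unfolding the definition of a cell gives a tree whose leaves are stored cells. The number of nodes of this tree is the \emph{size} of the cell. A cell can be evaluated in time proportional to its size.

A \emph{job} consists of a list of $O(g)$ boxes and a short code. The code describes at most $g^2$ sequences, each consisting of at most $g^2$ sums, where a sum has at most four cells of the listed boxes as its terms. The \emph{answer} to the job is a short string giving the position of the first minimum in each sequence.

\begin{lemma}\label{lem:jobs}
Consider a system of boxes with $N$ stored cells and $K$ linked boxes, in which every cell has size at most $g$. After a one-time preprocessing of $O(n)$ time, any batch of $K'$ jobs can be answered in $O(N+g(K+K'))$ time. Each answer is wrong with probability at most $\eta=2^{-\sqrt{\log n}}\polylog n$, over fresh random bits. A wrong answer still names some position in each sequence.
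\end{lemma}

Thus a linked box costs only $O(g)$ time, although it has $g^2$ cells. We prove the lemma in Section~\ref{sec:jobs}.

\section{Optimal Search Trees in Subquadratic Time}

\subsection*{Preparations}

We first describe a decomposition of the table with a parameter $B\le\log n$. It depends only on the input. The algorithm will use it for three values of $B$.

\paragraph{Tiles.}
Let $b$ be the least power of two that is at least $(n+2)/B$. Cut $\{0,\dots,n+1\}$ into at most $B$ consecutive \emph{blocks} of $b$ indices, the last possibly shorter. For blocks $I\le J$, the \emph{tile} $(I,J)$ is the set of entries in $I\times J$. It is \emph{diagonal} if $I=J$. Its \emph{middle} $M$ is the set of indices strictly between $I$ and $J$.

Put $\mu(I,J)=r_{\max M}-\ell_{\min M}$, or $\mu(I,J)=0$ if $M$ is empty. Let $\omega(I)$ be the total weight of the keys of $I$ and of the gaps adjacent to them. The tile is \emph{exceptional} if
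\[
\min\{\omega(I),\omega(J)\}>\mu(I,J)/10,
\]
and \emph{ordinary} otherwise. In particular, tiles with an empty middle are exceptional.

\begin{lemma}\label{lem:tiles}
There are $O(B)$ exceptional tiles, with $O(n^2/B)$ entries in total. If $B'\le B$, every exceptional tile for $B$ is contained in an exceptional tile for $B'$.
\end{lemma}

\begin{proof}
Charge each exceptional tile to its block of smaller $\omega$. Suppose that $(I,J_1),\dots,(I,J_m)$ are charged to $I$, where $I<J_1<\dots<J_m$. The blocks $J_2,\dots,J_{m-2}$ and their adjacent gaps all contribute to $\mu(I,J_m)$, and each gap is adjacent to at most two blocks. Hence
\[
(m-3)\,\omega(I)/2\le\mu(I,J_m)<10\,\omega(I),
\]
so $m\le22$. The same holds to the left of $I$. For the second claim, the block partitions are nested, and enlarging blocks can only increase $\omega$ and decrease $\mu$.
\end{proof}

\paragraph{Regions.}
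Fix an ordinary tile $(I,J)$, and assume that $\omega(J)\le\mu(I,J)/10$. In the other case we reverse the order of the keys and use the mirror image of everything that follows.

\begin{lemma}\label{lem:groups}
The block $I$ can be partitioned into $s=O(\log n)$ nonempty intervals $G_1,\dots,G_s$, numbered from right to left, such that the following holds for all $i\in G_t$ and $j\in J$. The root $\rho(i,j)$ lies strictly between $G_t$ and $J$. If $t>10$, it lies in $G_{t-10}\cup\dots\cup G_{t-1}$.
\end{lemma}

\begin{proof}
Let $m=\min J-1$, and put $x_k=r_m-r_k$ for $k\le m$. Divide $I$ into classes according to $\lfloor\log_{3/2}x_i\rfloor$. Split each class into its last index and the rest. The nonempty parts are the intervals $G_t$.

Let $i\in G_t$, $j\in J$ and $k=\rho(i,j)$. Since $x_i\ge\mu(I,J)\ge10\,\omega(J)$, we have $x_i\le w(i,j)\le1.1x_i$. Lemma~\ref{lem:balance} gives
\begin{equation}\label{eq:step}
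r_{k-1}-r_i<\tfrac34x_i\qquad\text{and}\qquad r_{k+1}-r_i\ge\tfrac13x_i .
\end{equation}
The first inequality implies $k-1<m$, so $k$ is to the left of $J$. If $k$ were in $G_t$, then $G_t$ would not be a singleton, and $k+1$ would be in the class of $i$. But the second inequality gives $x_{k+1}\le\frac23x_i$. So $k$ is to the right of $G_t$.

Finally, let $k'=\min\{k-1,\max I\}$. By~\eqref{eq:step}, $x_{k'}>x_i/4>(2/3)^4x_i$. Hence $k'$ lies in the class of $i$ or in one of the next four classes, and $k'\in G_{t'}$ for some $t'\ge t-9$. If $t>10$ then $t'\ge2$, so $k'\neq\max I$. Therefore $k=k'+1\in G_{t'}\cup G_{t'-1}$.
\end{proof}

For $t\ge10$ put $A_t=G_{t-9}\cup\dots\cup G_t$. By the lemma, a right spine that starts in $I$ to the left of $A_t$ must visit $A_t$. We will take long shortcuts to those sets $A_t$ that are small.

\begin{lemma}\label{lem:cuts}
One can go from $0$ to $s$ in $O(B\lambda)$ increasing steps, such that every step $t\to t'$ either has $t'=t+1$, or has $t\ge10$ and $(t'-t)|A_t|\le b/B$.
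\end{lemma}

\begin{proof}
Take unit steps until $t=\min\{10,s\}$. From then on keep a stride $\sigma$, initially $1$, with the invariant that $\sigma=1$ or $\sigma|A_t|\le b/B$. If $t+\sigma\ge s$, finish at $s$. Otherwise let $u$ minimize $|A_u|$ over the integers of the window $(t+\sigma/2,\,t+\sigma]$. If $2\sigma|A_u|\le b/B$, step to $u$ and double $\sigma$. If not, step to $t+\sigma$ and reset $\sigma$ to $1$.

At a reset, the sizes $|A_u|$ in the window add up to more than $b/(4B)$. The windows of different resets are disjoint, and $\sum_u|A_u|\le10b$. So there are at most $40B$ resets. There are $O(\log s)=O(\lambda)$ consecutive doublings at most.
\end{proof}

A step $t\to t'$ defines the \emph{region} $X\times J$, where $X=G_{t+1}\cup\dots\cup G_{t'}$. Each ordinary tile is thus partitioned into $O(B\lambda)$ rectangular regions. We order the tiles by increasing distance between their two blocks, and the regions of a tile by increasing $t$. Viewing entries as intervals, a subinterval of an entry never lies in a later tile, or in a later region of the same tile.

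\paragraph{Rules.}
Each region has a \emph{rule}, which consists of an ordered set of \emph{candidates} $\kappa$ and a value $f(e,\kappa)$ for each entry $e=(i,j)$ of the region.

If $t'=t+1$ we use the \emph{plain rule}. Its candidates are the keys $k$ strictly between $X$ and $J$, in increasing order, and
\begin{equation}\label{eq:plain}
f(e,k)=c(i,k)+c(k,j)+\ell_j-r_i .
\end{equation}
The \emph{children} of $e$ under $k$ are $(i,k)$ and $(k,j)$.

If $t'>t+1$ we use the \emph{spine rule}. Its candidates are the pairs $(h,a)$ with $1\le h\le t'-t$ and $a\in A_t$, ordered by decreasing $h$ and then by increasing $a$. Define the \emph{spine table}
\[
S_h(i,a)=\min\sum_{u=0}^{h-1}\bigl(c(k_u,k_{u+1})-r_{k_u}\bigr),
\]
where the minimum is over all sequences $i=k_0<\dots<k_h=a$ with $k_0,\dots,k_{h-1}\in X$. If there is no such sequence, put $S_h(i,a)=U$. Then
\begin{equation}\label{eq:spine}
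f(e,(h,a))=S_h(i,a)+c(a,j)+h\ell_j ,
\end{equation}
and the only child of $e$ is $(a,j)$.

Under either rule, the children lie in earlier tiles or in earlier regions of the same tile. The \emph{witness} $\kappa(e)$ is the first candidate that minimizes $f(e,\cdot)$.

\begin{lemma}\label{lem:rules}
In every region, $f(e,\kappa(e))=c(e)$, and $\kappa(i,j)$ is nondecreasing in $i$ and in $j$. The monotonicity also holds for~\eqref{eq:plain} on any tile with a nonempty middle, when the candidates are the keys of the middle.
\end{lemma}

\begin{proof}
For the plain rule, $\rho(e)$ is a candidate by Lemma~\ref{lem:groups}. For candidates $k<k'$, inequality~\eqref{eq:qi} shows that $f((i,j),k')-f((i,j),k)$ is nonincreasing in $i$ and in $j$. So the first minimizer is nondecreasing. This also proves the last assertion.

For the spine rule, let $k_0=i$ and $k_{u+1}=\rho(k_u,j)$, and stop at the first $k_h\notin X$. By Lemma~\ref{lem:groups}, $(h,k_h)$ is a candidate, and by~\eqref{eq:rec} its value is at most $c(e)$. Conversely, the value of a candidate $(h',a')$ is either at least $U$, or is the cost of a tree for $e$ whose right spine begins with a sequence $k'_1,\dots,k'_{h'}=a'$ as in the definition of $S_{h'}$. Hence the minimum is $c(e)$.

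If $(h',a')$ attains the minimum, that tree is optimal. Starting from $k'_0=i$, induction gives
\[
k'_{u+1}\ge\rho(k'_u,j)\ge\rho(k_u,j)=k_{u+1}\qquad\text{for }u<\min\{h,h'\}.
\]
Thus $h'\le h$, and $a'\ge k_h$ if $h'=h$. So $(h,k_h)$ is the witness. The same induction compares the sequences of smallest roots of $(i,j)$ and $(i',j')$, for $i\le i'$ and $j\le j'$, and proves monotonicity.
\end{proof}

A \emph{derivation} is a rooted tree of entries in which children are proper subintervals of their parent, and siblings span disjoint sets of gaps. We also require that a node in an ordinary tile is a leaf, or has the children given by some candidate of its region. That candidate need not be the witness.

\begin{lemma}\label{lem:size}
A derivation has $O(B^2\lambda)$ nodes in ordinary tiles.
\end{lemma}

\begin{proof}
Call a gap between two blocks a \emph{boundary}. A node in an ordinary tile spans a nonempty set of boundaries, and this set determines the tile. Any two of these sets are nested or disjoint, so fewer than $2B$ tiles occur. Nodes in the same tile span a common gap, so they lie on one root-to-leaf path. They therefore belong to distinct regions of the tile.
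\end{proof}

\paragraph{Computing Witnesses.}
Cut the indices into consecutive \emph{segments} of length $g$. This cuts the table of entries into boxes. It also cuts each matrix $S_h$, padded with zeros, into stored boxes. For each segment we keep further stored boxes with the numbers $-r_i$, and with the numbers $h\ell_j$ for each of the $O(\log n)$ relevant values of $h$.

A \emph{chunk} is a maximal run of candidates whose key ($k$ or $a$) lies in one segment and, for the spine rule, whose $h$ is the same. By Lemma~\ref{lem:cuts}, a rule has $O(n/g)$ chunks. For one box of entries and one chunk, all the terms of~\eqref{eq:plain} or~\eqref{eq:spine} lie in at most four boxes.

A \emph{witness search} is given a rectangle $\Omega$ of entries and a rule that is monotone on $\Omega$, as in Lemma~\ref{lem:rules}. We assume that each child $e'$ of an entry of $\Omega$ already has a cell, of value $\tilde c(e')\ge c(e')$. Let $\tilde f$ be $f$ with $\tilde c$ in place of $c$ at the children. Call $e$ \emph{good} if $\tilde f(e,\kappa(e))=f(e,\kappa(e))$. Since $\tilde f\ge f$, the witness of a good entry is the first minimizer of $\tilde f(e,\cdot)$ in every set of candidates that contains it.

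\begin{lemma}\label{lem:search}
A witness search can be carried out with $O(n^2\lambda/g)$ cell evaluations, $O(n^2\lambda/g)$ other operations, and one batch of $O(n^2/g^2)$ jobs. It reports a candidate for each $e\in\Omega$, retrievable in constant time, and has the following properties.
\begin{enumerate}
\item[(i)] Each box that meets $\Omega$ is declared \emph{narrow} or \emph{wide}, and $O(n^2/g^3)$ boxes are wide. For a narrow box inside $\Omega$, a linked box that expresses the values $\tilde f$ of its reported candidates can be formed in $O(g)$ time.
\item[(ii)] For each $e\in\Omega$ there is a set of $O(\log n)$ entries, which includes $e$ and depends only on $\Omega$ and $e$, with the following property. If all of them are good, then exactly one job examines the pair $(e,\kappa(e))$. If, in addition, that job is answered correctly, then $\kappa(e)$ is reported for $e$.
\end{enumerate}
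\end{lemma}

\begin{proof}
We use the following narrowing step. Its input is a rectangle $R$, a grid of squares, and an interval of candidates that meets $y$ chunks. Consider one diagonal of the grid, along which $i$ and $j$ increase together. The squares $Q_1,\dots,Q_u$ on it that meet $R$ are consecutive, and the lowest corners $e_2,\dots,e_u$ of $Q_2,\dots,Q_u$ lie in $R$. Find the first minimizer of $\tilde f$ for the median corner by scanning the interval. Split the interval there, keeping the minimizer in both parts, and recurse on the corners on either side. This takes $O((gy+u)\log(u+1))$ evaluations.

Assign to $Q_v$ the interval between the results for $e_v$ and $e_{v+1}$, using the ends of the given interval in place of the missing first and last results. The results are nondecreasing by construction, so the assigned intervals meet at most $y+u$ chunks in total, counted with multiplicity. Suppose that the given interval contains all witnesses of $R$, and that $e_v$, $e_{v+1}$ and their ancestors in the recursion are good. Then, by monotonicity, the interval of $Q_v$ contains all witnesses of $Q_v\cap R$.

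Apply the step first to $\Omega$ and all candidates, with squares of side $\Gamma=g\lceil\log n\rceil$ aligned with the boxes. There are $O(n/\Gamma)$ diagonals, so this takes $O((n/\Gamma)\,n\log n)=O(n^2/g)$ evaluations. If square $Q$ receives $y_Q$ chunks, then $\sum_Qy_Q=O(n^2/(\Gamma g))$.

Apply the step again to each $Q\cap\Omega$ and its interval, now with the boxes as squares. The number of evaluations is
\[
O\Bigl(\sum_Q\frac{\Gamma}{g}\Bigl(g\,y_Q+\frac{\Gamma}{g}\Bigr)\lambda\Bigr)=O(n^2\lambda/g),
\]
and the boxes receive $O\bigl(\sum_Q(\Gamma/g)(y_Q+\Gamma/g)\bigr)=O(n^2/g^2)$ chunks in total.

Divide the chunks of each box into runs of $g$ chunks, the last possibly shorter. For each run create a job that minimizes $\tilde f(e,\cdot)$ over the run, for every position $e$ in the box. Results for positions outside $\Omega$ are ignored. The code of the job depends only on the type of the rule and on the positions of the chunks within their segments, so the job is formed in $O(g)$ time.

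A box is narrow if it has only one job. The answer to that job gives the reported candidates, and a table lookup turns it into the code of a linked box. A wide box has more than $g$ chunks, so the wide boxes have $O(n^2/g^3)$ jobs altogether. For each entry of $\Omega$ in a wide box, evaluate the candidates returned by the jobs of the box, and report the first best one. This takes $O(n^2/g)$ evaluations in total.

The set in (ii) consists of $e$ and of the corners on which the intervals of its square and its box depend.
\end{proof}

\subsection*{First Stage: Preprocessing}

Let $\theta=\lfloor\log^{1/1400}n\rfloor$, so that $g\ge\theta^{56}$. We construct three decompositions, called \emph{coarse}, \emph{medium} and \emph{fine}, with parameters
\[
B_0=\theta,\qquad B_1=\theta^3,\qquad B_2=\theta^{10}.
\]
Their roles are as follows. The exceptional medium tiles will be computed explicitly. The coarse rules make the evaluations needed for this cheap. The fine rules express the finished part of the table by so few stored numbers that every batch of jobs can afford to read them all.

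The decompositions, together with arrays that locate the tile and region of an entry in constant time, take $n\polylog n$ time to build. Next we compute $c$ and $\rho$ exactly on all diagonal coarse tiles, in $O(n^2/B_0)$ time by Lemma~\ref{lem:ky}. This gives $c$ on $I\times I$ for every block $I$ of the three decompositions.

Finally, we compute all spine tables. We have $S_1(i,a)=c(i,a)-r_i$ and
\[
S_h(i,a)=-r_i+\min_{k}\bigl\{c(i,k)+S_{h-1}(k,a)\bigr\},
\]
where $k>i$ ranges over the indices of $X$ from which a sequence of $h-1$ steps exists. By the mirror image of Lemma~\ref{lem:online}, each candidate $(h,a)$ takes $O(|X|)$ time. A spine rule has at most $b/B$ candidates, so a tile takes $O(b^2/B)$ time. Thus all the spine tables for parameter $B$ take $O(n^2/B)$ time and space. The padding, and the boxes for $-r_i$ and $h\ell_j$, add only $n\polylog n$ cells.

\subsection*{Second Stage: Dynamic Programming on Linked Boxes}

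We partition the entries into \emph{pieces} of four types:
\begin{enumerate}
\item[(a)] the diagonal coarse tiles;
\item[(b)] the coarse regions;
\item[(c)] the medium regions inside non-diagonal exceptional coarse tiles;
\item[(d)] the exceptional medium tiles inside non-diagonal exceptional coarse tiles.
\end{enumerate}
There are $Y=O(B_1^3\lambda)$ pieces. We process them in the coarse order, refined by the medium order inside each non-diagonal exceptional coarse tile. Every subinterval of an entry then lies in the same piece or in an earlier one.

For each entry of type (a) or (d) we will permanently record a value. For each entry of type (b) or (c) we will have a \emph{main candidate}, reported by a witness search with the rule of its piece. For a processed entry $e$, define $\val(e)$ to be its recorded value if it has one. Otherwise $\val(e)$ is the value of its main candidate, with $\val$ in place of $c$ at the children. We compute $\val$ on demand by recursion, and cache its values at entries of type (c).

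We also maintain a cell $\tilde c(e)$ for every processed entry. A box of the table is \emph{regular} if it lies within one piece and within one fine region. All other boxes that contain entries are \emph{irregular}. Irregular boxes are always stored, and initially hold zeros as placeholders. Regular boxes are created when their piece is processed. Any number about to be stored, recorded or cached as the cost of an entry is first capped at $U$, so it has $O(\log n)$ bits.

A piece $\Pi$ is processed in two steps.

\paragraph{Step 1: Solving the Piece.}
For type (a), the values are known from the first stage. We record them and store them in the cells of $\Pi$.

For types (b) and (c), we run a witness search on $\Pi$ with its rule, which gives the main candidates. Each narrow regular box of $\Pi$ becomes a linked box, by Lemma~\ref{lem:search}(i). For every other entry of $\Pi$, we evaluate $\tilde f$ at the reported candidate and store the result.

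For type (d), let $\Pi$ be the tile $(I,J)$, with middle $M$. If $M$ is nonempty, we run a witness search on $\Pi$ with formula~\eqref{eq:plain} and candidate set $M$. For each $(i,j)\in\Pi$, with reported candidate $k$, we compute
\[
F(i,j)=\val(i,k)+\val(k,j).
\]
If $M$ is empty we put $F(i,j)=U$. Then, for decreasing $i$ and increasing $j$, we compute
\begin{equation}\label{eq:exc}
\tilde c(i,j)=w(i,j)+\min\Bigl\{F(i,j),\ \min_{k\in I,\,k>i}\bigl(c(i,k)+\tilde c(k,j)\bigr),\ \min_{k\in J,\,k<j}\bigl(\tilde c(i,k)+c(k,j)\bigr)\Bigr\},
\end{equation}
except that $\tilde c(i,i+1)=0$. We record and store these values. The inner minima are found by interleaving one instance of Lemma~\ref{lem:online} for each row and one for each column, as in~\cite{GP90}, in $O(n^2/B_1^2)$ total time. This uses the quadrangle inequality only for the exact values on $I\times I$ and $J\times J$. It assumes nothing about $F$.

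\paragraph{Step 2: Compressing the Piece.}
For every fine region $\Phi$ that meets $\Pi$, we run a witness search on the rectangle $\Phi\cap\Pi$ with the rule of $\Phi$. All children lie in $\Pi$ or in earlier pieces, so their cells exist after Step~1. The searches are therefore independent of one another, and we answer all their jobs in \emph{one} batch.

We then replace all regular boxes of $\Pi$ simultaneously. A narrow box becomes a linked box that follows the reported fine candidates. A wide box becomes a stored box, holding the values $\tilde f$ of those candidates as evaluated before the replacement. From now on, no link refers to the coarse or medium spine table of $\Pi$, or to the numbers that Step~1 stored in its regular boxes.

\paragraph{Invariants.}
The following facts hold for all outcomes of the random choices.

First, $\tilde c(e)\ge c(e)$ and $\val(e)\ge c(e)$ for every processed entry. Indeed, every candidate has value at least $c(e)$, and we only substitute upper bounds into~\eqref{eq:plain}, \eqref{eq:spine} and~\eqref{eq:exc}.

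Second, the links are acyclic. Between pieces, every linked box follows a fine rule. Each table box on its list contains an entry that comes earlier in the fine order. If that box is linked too, it is regular, and so lies entirely in an earlier fine region. The temporary links of Step~1 lead only to stored boxes and to boxes of earlier pieces, and no older link leads to a regular box of $\Pi$.

Third, every cell has size $O(B_2^2\lambda)$. Between pieces this follows from Lemma~\ref{lem:size} for the fine decomposition, since the table cells in an unfolding form a derivation. A temporary link adds one node above at most two such unfoldings and two other stored cells. As $B_2^2\lambda=o(g)$, Lemma~\ref{lem:jobs} applies to every batch.

\subsection{The Running Time}

Each fine region lies in one medium tile, which meets $O(B_1\lambda)$ pieces. So the number of pieces and the total number of witness searches are, respectively,
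\[
Y=O(\theta^9\lambda)\qquad\text{and}\qquad Z=O(B_2^3\lambda\cdot B_1\lambda)=O(\theta^{33}\lambda^2).
\]

\paragraph{Cell Evaluations.}
An irregular box lies in an exceptional fine tile, or crosses the border of a piece, a fine tile or a fine region. Boxes of the latter kind have $n\polylog n$ cells in total. Hence there are $O(n^2/B_2)$ irregular cells. By Lemma~\ref{lem:tiles}, pieces of types (b) and (c) do not meet exceptional fine tiles, so filling their irregular cells takes only $n\polylog n$ time. All other cell evaluations are for searches and wide boxes. They take time
\[
O\bigl(Z\cdot(n^2\lambda/g)\cdot B_2^2\lambda\bigr)=O(n^2\lambda^4/\theta^3).
\]

\paragraph{Batches.}
There are at most $2Y$ batches. The system of boxes for a batch has $O(n^2/g^2)$ linked boxes. Its stored cells are:
\begin{itemize}
\item the irregular cells, the fine spine tables, and the boxes for $-r_i$ and $h\ell_j$, which have $O(n^2/B_2)$ cells together;
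\item the $O(Zn^2/g)$ cells of wide boxes;
\item the spine table of the current piece, if it has one, or its entries, if it has type (a) or (d).
\end{itemize}
The last item adds up to $O(n^2/B_0)$ over all pieces. There are $O(Zn^2/g^2)$ jobs in all. By Lemma~\ref{lem:jobs}, the batches take time
\[
O\Bigl(\frac{Yn^2}{B_2}+\frac{YZn^2}{g}+\frac{n^2}{B_0}\Bigr)=O(n^2\lambda/\theta).
\]

\paragraph{Exceptional Tiles.}
Recurrence~\eqref{eq:exc} takes $O(n^2/B_1)$ time over all pieces of type (d), and the values $F$ require $O(n^2/B_1)$ top-level calls to $\val$. The recursion tree of such a call is a derivation for the coarse decomposition. By Lemma~\ref{lem:size}, it has $O(B_0^2\lambda)$ nodes of type (b). Because of the cache, each of the $O(n^2/B_0)$ entries of type (c) is expanded at most once in the whole algorithm. Every other call returns in constant time and is charged to its caller. The total is
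\[
O\Bigl(\frac{n^2}{B_1}\,B_0^2\lambda+\frac{n^2}{B_0}\Bigr)=O(n^2\lambda/\theta).
\]

Together with the first stage, the running time is $O(n^2\lambda/\theta)=O(n^2/\log^{1/1500}n)$, regardless of the random choices.

\subsection{The Error Probability and Recovering the Tree}

There are too many jobs for a union bound over all of them. Instead we show that each entry depends on few answers.

Call an entry $e$ \emph{sound} if every candidate reported for it so far was its witness in the search concerned, and every number stored or recorded for it in Steps~1 and~2 was $c(e)$. Cached values of $\val$ are not counted here. Let $\eps_m$ be the maximum, over all entries, of the probability of being unsound after $m$ of the $2Y$ steps. Thus $\eps_0=0$.

\begin{lemma}\label{lem:value}
After $m$ steps, for each entry $e$ whose piece has been solved, the probability that $\tilde c(e)\ne c(e)$ or $\val(e)\ne c(e)$ is $O(\eps_m\log^2n)$.
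\end{lemma}

\begin{proof}
Expand $e$ by true witnesses, for as long as a rule applies, in three ways: by the rules of the pieces of types (b) and (c); by the fine rules; and by the rule of its piece once, followed by the fine rules. These three trees depend only on the input. If all their nodes are sound, then the evaluations of $\val(e)$ and $\tilde c(e)$ follow these trees until they reach correct numbers, and both return $c(e)$.

By Lemma~\ref{lem:rules}, the nodes of each of the three trees correspond to subtrees of a single optimal search tree for $e$. Every expanded node spans a boundary between fine blocks. By the height bound of Lemma~\ref{lem:balance}, each boundary is spanned by $O(\log n)$ of these subtrees. So each tree has $O(B_2\log n)=O(\log^2n)$ nodes, and a union bound completes the proof.
\end{proof}

\begin{lemma}\label{lem:error}
We have $\eps_{m+1}\le O(\log^3n)\,\eps_m+2\eta$.
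\end{lemma}

\begin{proof}
Consider an entry $e$ in a witness search of step $m+1$. An entry is good if the cells of the children under its witness are correct. By Lemma~\ref{lem:value}, the $O(\log n)$ fixed entries of Lemma~\ref{lem:search}(ii) are all good, except with probability $O(\eps_m\log^3n)$. In that case, the job that examines $(e,\kappa(e))$ is determined before the random bits of the batch are drawn, and fails with probability at most $\eta$. If it succeeds, the witness is reported for $e$, and any number $\tilde f$ that is stored for $e$ equals $c(e)$.

It remains to consider a value computed by~\eqref{eq:exc} in a piece $\Pi$ of type (d). Fix an optimal tree for $e$, and descend in it while staying in $\Pi$: from $(i,j)$ with root $k$, go to $(k,j)$ if $k\in I$, and to $(i,k)$ if $k\in J$. The descent ends at an entry $(i,i+1)$, whose value is exact, or at an entry $e'$ with an optimal root in $M$. In the latter case $w(e')+F(e')=c(e')$, provided that the witness of $e'$ is reported and $\val$ is correct at its two children. This fails with probability at most $O(\eps_m\log^3n)+\eta$. If it does not fail, then~\eqref{eq:exc} gives the exact value at every entry of the descent, including $e$.
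\end{proof}

After all the steps we therefore have
\[
\eps_{2Y}\le\eta\,(\log n)^{O(Y)}=2^{-\sqrt{\log n}+O(\theta^9\lambda^2)}=2^{-(1-o(1))\sqrt{\log n}}.
\]
A cell is evaluated in $O(g)$ time, so Lemma~\ref{lem:value} now gives Theorem~\ref{thm:oracle}.

We construct the tree from the top down, starting at $(0,n+1)$. At an entry of type (a) we use the exact roots from the first stage. At any other entry $(i,j)$ with $j>i+1$, we scan all $k$ and choose the smallest one that minimizes $\tilde c(i,k)+\tilde c(k,j)$. Since $\tilde c\ge c$, this is $\rho(i,j)$ whenever the two cells for $k=\rho(i,j)$ are correct.

The optimal tree defined by the roots $\rho$ has $O(B_0\log n)$ subtrees that are not of type (a), since each of them spans a boundary between coarse blocks. By a union bound, we recover this tree with probability at least $1-2^{-\frac12\sqrt{\log n}}$. If the number of scans exceeds $\log^2n$, we stop and output an arbitrary search tree. The recovery thus takes $n\polylog n$ time. This proves Theorem~\ref{thm:main}, given Lemma~\ref{lem:jobs}. \qed

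\section{Answering Jobs in Bulk}\label{sec:jobs}

We now prove Lemma~\ref{lem:jobs}. A job is answered by comparing every two sums in each of its sequences, which makes at most $g^6$ comparisons. We show that each comparison is decided by some short residues and a single digit of each cell involved. We then show how to fetch all these digits together.

\paragraph{Digits.}
Let $D=g^9$, and choose $\beta=O(\log n/D)$ so that every stored number has absolute value less than $2^{D\beta}$. Write each stored number as $x=\sum_{t=0}^{D-1}x_t2^{t\beta}$, where the $x_t$ are the base-$2^\beta$ digits of $|x|$, multiplied by the sign of $x$. Define digit $t$ of a linked cell as the sum of the digits $t$ of its terms, without carries. Since cells have size at most $g$, every digit has $\beta+O(\log g)$ bits.

A comparison asks for the sign of a signed sum $z$ of at most eight cells. Let $z_t$ be the same signed sum of their digits $t$, and put $\Lambda=8g$. Then $|z_t|\le\Lambda(2^\beta-1)$. Define prefixes by $P_D=0$ and $P_t=2^\beta P_{t+1}+z_t$. We have $P_0=z$ and
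\[
\bigl|z-2^{t\beta}P_t\bigr|<\Lambda\,2^{t\beta}.
\]
Let $\tau$ be the largest $t$ with $|P_t|\ge\Lambda$, or $0$ if there is none. It follows that
\begin{equation}\label{eq:sign}
\operatorname{sign}z=\operatorname{sign}\bigl(2^\beta P_{\tau+1}+z_\tau\bigr),\qquad\text{and}\qquad|P_{\tau+1}|<\Lambda .
\end{equation}

\paragraph{Locating the Deciding Digit.}
Let $H=2^{\lceil\sqrt{\log n}\rceil}$. Choose a random prime $\pi$ from a precomputed list of $\Omega(H/\log H)$ primes in $[H,2H]$. For each box, compute the residues modulo $\pi$ of all digits of all its cells. They form a string of $O(g^{11}\sqrt{\log n})$ bits.

For a stored box this takes $O(g^2)$ time: cut each number into $O(1)$ parts, each consisting of whole digits and having at most $\frac12\log n$ bits, and use table lookups. Linked boxes are treated in topological order. The residue strings of $O(g)$ boxes have $O(g^{12}\sqrt{\log n})=O(\log^{0.98}n)$ bits together, so their concatenation is short. A linked box is therefore handled by $O(g)$ concatenations and one lookup.

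In the same way, each job collects the residues of its boxes in $O(g)$ time. These determine $P_t\bmod\pi$ for all its comparisons and all $t$. For each comparison, the job takes $\tau$ to be the largest $t$ for which $P_t$ is not congruent to an integer in $(-\Lambda,\Lambda)$, or $0$ if there is none. It takes $P_{\tau+1}$ to be the integer of that interval with the appropriate residue, which is unique since $\pi>2\Lambda$.

Both are correct unless $\pi$ divides a nonzero number $P_t-y$ with $|y|<\Lambda$. One job gives rise to $O(g^6D\Lambda)$ such numbers, each with $O(\log n)$ bits and hence $O(\log n)$ prime factors. So the job errs with probability at most $2^{-\sqrt{\log n}}\polylog n$.

\paragraph{Fetching the Digits.}
By~\eqref{eq:sign}, the job now needs only $z_\tau$ for each comparison, and thus at most $8g^6$ digits of cells. A \emph{request} to a box is a set of at most $g^8$ pairs (cell, digit index), encoded as a mask of $g^2D$ bits. Its \emph{reply} lists the corresponding digits in a fixed order. A reply has $g^8(\beta+O(\log g))=O(\log n/g)$ bits, so requests and replies are short. Each job sends one request to each box on its list, forming it by a table lookup.

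Visit the boxes in an order in which each box precedes those on its list. When a box is visited, all requests to it have arrived. Group them into \emph{bundles}. A request of size at least $g^8/2$ is a bundle by itself, and smaller requests are accumulated until their sizes add up to at least $g^8/2$. Thus the sizes in a bundle add up to at most $g^8$, and to at least $g^8/2$ in all but one bundle of the box. The union of a bundle is again a request.

A linked box forwards each union as follows. For each of the four term positions in its sums and each box on its list, it sends one request for the digits needed from that box in that position. Each of these $O(g)$ requests is no larger than the union, and is formed by one lookup.

Every pair in a forwarded request can be charged to its own node in the unfolding of a pair requested by a job. Since cells have size at most $g$, the sizes of all requests add up to at most $8g^7K'$. The number of bundles therefore exceeds the number of boxes by at most
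\[
\frac{8g^7K'}{g^8/2}=\frac{16K'}{g}.
\]

Replies are computed in the opposite order. A stored box answers the union of a bundle in $O(g^2)$ time, with $O(1)$ lookups per cell. A linked box answers it in $O(g)$ time, adding in the replies to its forwarded requests with one lookup each. One more lookup per request extracts its reply from that of the union. Each job, and each bundle at a linked box, sends $O(g)$ requests. The total time is therefore
\[
O\bigl(N+gK+gK'+g^2\cdot K'/g\bigr)=O\bigl(N+g(K+K')\bigr).
\]

Finally, each job concatenates its replies, which contain at most $8g^6$ digits altogether. This string, the residues and the code of the job are all short. By~\eqref{eq:sign}, they determine all its comparisons whenever the deciding digits were located correctly, so one lookup gives the answer. If the computed signs for a sequence are inconsistent, the table returns its first position. This proves Lemma~\ref{lem:jobs}. \qed

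\end{document}
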